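\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\sll}{/\!\!/}
\newcommand{\slll}{/\!\!/\!\!/}
\newcommand{\avg}{\frac{1}{|B_R|}\int_{B_R}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ad}{Ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
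\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Complete hyperk\"ahler manifolds and their quotients]{Global structure of complete hyperk\"ahler manifolds and their quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a structure theorem for complete hyperk\"ahler manifolds, with no assumption at infinity. The universal cover has two factors: the fundamental group acts cocompactly on one, and the other carries an invariant function which is strictly plurisubharmonic in the quaternionic sense. As a consequence, a complete non-compact manifold with holonomy $\Sp(n)$ has volume growth at least $R^n$, and all but countably many of its complex structures have no compact subvariety of positive dimension. We also show that tri-holomorphic Killing fields grow at most linearly. Hence, on a complete manifold, the integrability hypothesis in Mayrand's theorems on singular hyperk\"ahler quotients always holds. Finally, we prove that hyperk\"ahler moment maps of effective torus actions are surjective, and that those of circle actions have connected fibres.
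\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

The hyperk\"ahler quotient $M\slll K=\mu^{-1}(0)/K$ of \cite{HKLR} is well understood near each of its points. Dancer--Swann \cite{DS97} decomposed it into hyperk\"ahler manifolds, and Mayrand \cite{May} proved that this decomposition is a Whitney stratification of a complex space, with linear local models. For the recent local theory of general symplectic singularities, see \cite{NO,Oda}.

Much less is known globally. Mayrand's theorems assume that the action extends to the complexification $K_\C$, and this has to be checked in each example. Even for a circle, there is no obvious reason for the quotient to be non-empty or connected. In symplectic geometry, such questions are settled by assuming that $M$ is compact \cite{Ati,GS}. But hyperk\"ahler moment maps are harmonic, so they are constant on compact manifolds. The natural hypothesis is completeness. The difficulty is that, unless one prescribes asymptotics or a large symmetry group, little is known about complete hyperk\"ahler manifolds beyond what follows from Ricci-flatness.

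This paper develops a global theory from one curvature identity: the sectional curvatures between a tangent vector and an orthonormal basis of a quaternionic line add up to zero. Because of it, quaternionic plurisubharmonic functions behave as though the manifold were non-negatively curved.

First, we prove a structure theorem for every complete hyperk\"ahler manifold. Apart from a factor on which the fundamental group acts cocompactly, there is always a strictly plurisubharmonic function. This forces each remaining quaternionic dimension to contribute to the volume growth, and it excludes compact subvarieties.

Second, we prove a sharp bound for the growth of tri-holomorphic Killing fields. It shows that Mayrand's hypothesis is automatic on complete manifolds.

Third, we combine these methods with the stratification to study quotients globally. We obtain hyperk\"ahler counterparts of the convexity theorem of Atiyah and Guillemin--Sternberg for tori, and of their connectedness theorem for circles.

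\subsection{Statements of results}

Let $(M,g,\I,\J,\K)$ be a connected hyperk\"ahler manifold of real dimension $4n$, and write $(\I_0,\I_1,\I_2,\I_3)=(1,\I,\J,\K)$. Its \defn{complex structures} are the $a\I+b\J+c\K$ with $a^2+b^2+c^2=1$. The \defn{quaternionic Hessian} of a function $u$ is
\[
\cH u(Y,Z)\coloneqq\frac14\sum_{a=0}^3\nabla^2u(\I_aY,\I_aZ).
\]
Following \cite{AV}, we call $u$ \defn{plurisubharmonic} if $\cH u\ge0$, \defn{strictly plurisubharmonic} if $\cH u>0$, and \defn{pluriharmonic} if $\cH u=0$. These words have their quaternionic meaning throughout. We write $B_R$ for the ball of radius $R$ about a fixed point $p$, and $|B_R|$ for its volume.

\begin{theorem}\label{thm:structure}
Let $M$ be a complete hyperk\"ahler manifold. Then, its universal cover has a $\pi_1(M)$-invariant splitting $\widetilde M=P\times N$ into hyperk\"ahler manifolds, possibly points, with the following properties.
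\begin{itemize}
\item[\textup{(i)}] \textbf{\emph{Cocompactness.}} The group $\pi_1(M)$ acts cocompactly on $P$.
\item[\textup{(ii)}] \textbf{\emph{Convexity.}} There is a smooth, $\pi_1(M)$-invariant, strictly plurisubharmonic function on $N$ with bounded gradient.
\item[\textup{(iii)}] \textbf{\emph{Volume growth.}} If $\dim N=4m$, then there is $c>0$ such that the balls of $M$ satisfy $|B_R|\ge cR^m$ for all $R\ge1$.
\end{itemize}
\end{theorem}

By Cheeger--Gromoll \cite{CG}, $P$ is the product of a flat space and a compact manifold. The most important case is when $P$ is a point:

\begin{corollary}\label{cor:main}
Let $M$ be a complete hyperk\"ahler manifold of dimension $4n$. Suppose either that $M$ is non-compact with holonomy $\Sp(n)$, or that $M$ is simply connected with no compact factor. Then:
\begin{itemize}
\item[\textup{(i)}] $M$ has a smooth strictly plurisubharmonic function with bounded gradient.
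\item[\textup{(ii)}] There is $c>0$ such that $|B_R|\ge cR^n$ for all $R\ge1$.
\item[\textup{(iii)}] For all but countably many of its complex structures, $M$ has no compact complex subvariety of positive dimension. In particular, $M$ has no compact hyperk\"ahler submanifold of positive dimension.
\end{itemize}
\end{corollary}

\begin{remark}
To my knowledge, the only general lower bound previously available in (ii) was the linear one of Calabi and Yau \cite{Yau76}. Under the assumption of an asymptotically cylindrical end, Haskins--Hein--Nordstr\"om \cite{HHN} excluded holonomy $\Sp(n)$ for simply connected manifolds with $n\ge2$. Part (ii) excludes all volume growth slower than $R^n$, with no assumption on the end. The exponents in Theorem \ref{thm:structure} and Corollary \ref{cor:main} are sharp, as shown by products of ALH gravitational instantons, which have linear volume growth \cite{Hein}. I do not know whether equality occurs with holonomy exactly $\Sp(n)$ when $n\ge2$.
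\end{remark}

\begin{remark}
The model for Theorem \ref{thm:structure} is the theory of K\"ahler manifolds with non-negative bisectional curvature. There, Wu \cite{Wu} proved the plurisubharmonicity of Busemann functions, Ni--Tam \cite{NT} used the heat flow to obtain strict plurisubharmonicity and splittings, and Chen--Zhu \cite{CZ} bounded the volume growth from below. We borrow all three ideas. The point is that hyperk\"ahler manifolds need no curvature hypothesis. The curvature identity itself is classical, and was used for comparison theorems in quaternionic K\"ahler geometry by Kong--Li--Zhou \cite{KLZ}.
\end{remark}

Next, we consider symmetries. A Killing field is \defn{tri-holomorphic} if it preserves each of $\I,\J,\K$.

\begin{theorem}\label{thm:growth}
Let $X$ be a Killing field on a complete hyperk\"ahler manifold.
\begin{itemize}
\item[\textup{(i)}] If $X$ is tri-holomorphic, then $R^{-1}\max_{\overline B_R}|X|$ is a non-increasing function of $R$.
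\item[\textup{(ii)}] If $X$ preserves the real span of $\I,\J,\K$, then $\max_{\overline B_R}|X|=O(R\log R)$.
\end{itemize}
\end{theorem}

The function in (i) is constant for linear fields on $\H^n$ and $p=0$. The proof is a quaternionic counterpart of Liu's three-circle theorem \cite{Liu}.

\begin{remark}
Hitchin \cite{Hit} showed that $L^2$ harmonic forms lie in the middle degree when a K\"ahler form has a primitive of linear growth. His argument also allows growth $r\log r$, by cutting off with functions of $\log\log r$. Hence, by (ii), his vanishing theorem holds on every complete hyperk\"ahler manifold with a Killing field that rotates the K\"ahler forms.
\end{remark}

Now let $(M,K,\mu)$ be a \defn{tri-Hamiltonian} hyperk\"ahler manifold. That is, $K$ is a compact Lie group preserving $g,\I,\J,\K$, and $\mu:M\to\mathfrak k^*\otimes\R^3$ is an equivariant moment map. Let $\mu_\R\coloneqq\mu_\I$ and $\mu_\C\coloneqq\mu_\J+i\mu_\K$.

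\begin{theorem}\label{thm:quotient}
Let $(M,K,\mu)$ be a complete connected tri-Hamiltonian hyperk\"ahler manifold.
\begin{itemize}
\item[\textup{(i)}] \textbf{\emph{Integrability.}} For every complex structure, the action extends to a holomorphic action of $K_\C$. Consequently, \cite[Theorems 1.2--1.4]{May} hold for $(M,K,\mu)$. In particular, $M\slll K$ is the analytic Hilbert quotient by $K_\C$ of the semistable part of $\mu_\C^{-1}(0)$, and is a Whitney stratified complex space.
\item[\textup{(ii)}] \textbf{\emph{Non-compactness.}} If $M$ is as in Corollary \ref{cor:main}, then no stratum of $M\slll K$ of positive dimension has compact closure. In particular, every compact connected component of $M\slll K$ is a point.
\item[\textup{(iii)}] \textbf{\emph{Surjectivity.}} If $K$ is a torus acting effectively, then $\mu$ is surjective.
\item[\textup{(iv)}] \textbf{\emph{Connectedness.}} If $K$ is a circle, then every fibre of $\mu$ is connected.
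\end{itemize}
\end{theorem}

\begin{remark}
The arXiv source of \cite{May} contains a commented-out suggestion that completeness might imply integrability, and (i) confirms it. Part (ii) says that a K3 surface, for example, is never a finite-dimensional quotient of a complete simply connected manifold without compact factors. For $\dim K=n$, parts (iii) and (iv) go back to Bielawski's classification of toric hyperk\"ahler manifolds of finite topological type \cite{Bie}. Here, nothing is assumed on the topology of $M$ or on the properness of $\mu$. Part (iii) fails for non-abelian groups, such as $\Sp(1)$ acting on $\H$. We do not prove (iv) for tori of higher dimension.
\end{remark}

\subsection{Organization of the paper}

Background material is collected in \S\ref{sec:prelim}. Theorem \ref{thm:structure} and Corollary \ref{cor:main} are proved in \S\ref{sec:psh}, Theorem \ref{thm:growth} in \S\ref{sec:growth}, and Theorem \ref{thm:quotient} in \S\ref{sec:quotient}.

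\section{Preliminaries}\label{sec:prelim}

This section records the basic identities for the quaternionic Hessian, and the results we quote on Ricci-flat manifolds and hyperk\"ahler quotients. From now on, $M$ is a complete connected hyperk\"ahler manifold of dimension $4n$. We use the Laplacian $\Delta=\operatorname{tr}\nabla^2$ on both functions and tensors, and write $\Rm(Y,Z,Z,Y)$ for the sectional curvature of an orthonormal pair.

\subsection{The quaternionic Hessian}

Let $\cQ$ be the parallel bundle of symmetric bilinear forms invariant under $\I,\J,\K$. Each element of $\cQ$ has an orthonormal eigenbasis of the form $(\I_ae_j)$, where $1\le j\le n$, and hence has $n$ \defn{quaternionic eigenvalues}. The form $\cH u$ is the orthogonal projection of $\nabla^2u$ onto $\cQ$, and its trace is $\Delta u$. If $L$ is the quaternionic line spanned by a unit vector $Y$, we put
\[
\Delta_Lu\coloneqq\sum_{a=0}^3\nabla^2u(\I_aY,\I_aY)=4\cH u(Y,Y),
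\]
and we write $\nabla_Lu$ for the projection of $\nabla u$ onto $L$.

For non-smooth functions, $\cH u$ is a distribution. Thus, a Lipschitz function $u$ is plurisubharmonic if and only if
\begin{equation}\label{eq:weak}
-\int_M\ip{du,\dv\phi}\ge0
\end{equation}
for all compactly supported Lipschitz sections $\phi\ge0$ of $\cQ$. If $f$ is smooth, convex and increasing with bounded derivative, then $f(u)$ is plurisubharmonic as well. To see this, apply \eqref{eq:weak} to $f'(u)\phi$.

\begin{lemma}\label{lem:curv}
For all tangent vectors $Y,Z$, we have $\sum_{a=0}^3\Rm(\I_aY,Z,Z,\I_aY)=0$.
\end{lemma}

\begin{proof}
On the K\"ahler manifold $(M,\I)$, the Bianchi identity gives
\[
\Rm(Y,Z,Z,Y)+\Rm(\I Y,Z,Z,\I Y)=\Rm(Y,\I Y,\I Z,Z).
\]
Replace $Y$ by $\J Y$. The right-hand side changes sign, since $\J$ preserves the curvature and $\Rm(\J Y,\I\J Y,\cdot,\cdot)=-\Rm(\J Y,\J\I Y,\cdot,\cdot)$. Add the two identities.
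\end{proof}

\begin{lemma}\label{lem:commute}
We have $\cH\Delta=\Delta\cH$ on functions, and $\dv\Delta=\Delta\dv$ on sections of $\cQ$.
\end{lemma}

\begin{proof}
On a Ricci-flat manifold, the Hessian and the divergence intertwine $\Delta$ with the Lichnerowicz Laplacian $\Delta+2\mathring R$ on symmetric $2$-tensors \cite{Lic}. Here, $(\mathring RA)(Z,Z)=\sum_{i,j}\Rm(e_i,Z,Z,e_j)A(e_i,e_j)$. Diagonalizing $A\in\cQ$ and using Lemma \ref{lem:curv}, we get $\mathring RA=0$. Since $\mathring R$ is self-adjoint, its image is also orthogonal to $\cQ$. Both identities follow.
\end{proof}

\begin{lemma}\label{lem:moment}
Let $X$ be a tri-holomorphic Killing field with moment map $\mu:M\to\R^3$, so that $\nabla\mu_a=\I_aX$. Let $f$ be a smooth function on an open subset of $\R^3$. Then,
\[
\Delta_L(f\circ\mu)=|X_L|^2(\Delta f)\circ\mu
\quad\text{and}\quad
\Delta(f\circ\mu)=|X|^2(\Delta f)\circ\mu,
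\]
where $X_L$ is the projection of $X$ onto $L$. In particular, each $\mu_a$ is pluriharmonic, and so is $1/|\mu|$ on $\{\mu\ne0\}$.
\end{lemma}

\begin{proof}
The Hessian of $\mu_a$ is $\I_a\nabla X$. Since $\nabla X$ commutes with each $\I_b$ and $\sum_b\I_b^{-1}\I_a\I_b=0$ for $a\ne0$, we get $\cH\mu_a=0$. The three vectors $\nabla_L\mu_a=\I_aX_L$ are orthogonal and have equal length, so the chain rule gives the formulas.
\end{proof}

\subsection{Analysis on Ricci-flat manifolds}\label{sec:ricci}

The following facts hold on every complete Ricci-flat manifold. The constants depend only on the dimension.

\begin{itemize}
\item[(A1)] Non-negative harmonic functions are constant \cite{Yau75}.
\item[(A2)] Every non-negative superharmonic function $h$ satisfies the weak Harnack inequality
\[
\avg(h+R|dh|)\le C\inf_{B_R}h.
\]
This is Moser's inequality in the form of \cite{SC}. The gradient term follows from its $L^{1+\delta}$ version by testing with $h^{-\delta}$ times the square of a cutoff. Using a cutoff again, the measure $\nu=-\Delta h$ satisfies $\nu(B_R)\le CR^{-2}|B_R|\inf_{B_R}h$.
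\item[(A3)] Every harmonic function $E$ satisfies $\sup_{B_{R/2}}|E|^{1/2}\le C\avg|E|^{1/2}$ \cite{LS}.
\item[(A4)] On tensors, $|e^{t\Delta}\phi|\le e^{t\Delta}|\phi|$. The scalar heat kernel satisfies Gaussian bounds, and in particular is at most $C/|B_{\sqrt t}(x)|$ at $(x,x)$ \cite{LY}. If $u$ is Lipschitz, then $de^{t\Delta}u=e^{t\Delta}du$.
\item[(A5)] The wave operator $\cos(t\sqrt{-\Delta})$ preserves smooth compactly supported tensors, and enlarges supports by at most $|t|$ \cite{CGT}.
\end{itemize}

By Lemma \ref{lem:commute} and uniqueness for the wave equation, $\dv$ commutes with the wave operator on $C_c^\infty(\cQ)$. Fourier inversion then gives
\begin{equation}\label{eq:commute}
\dv\kappa(\sqrt{-\Delta})\phi=\kappa(\sqrt{-\Delta})\dv\phi
\end{equation}
for all $\phi\in C_c^\infty(\cQ)$ and all even Schwartz functions $\kappa$. This includes the heat operator.

\subsection{Hyperk\"ahler quotients}\label{sec:hkq}

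Let $(M,K,\mu)$ be tri-Hamiltonian. The \defn{strata} of $M\slll K$ are the connected components of its orbit-type subsets. There are countably many, and each is a hyperk\"ahler manifold obtained as follows \cite{DS97}. Let $M_H$ be the set of points with stabilizer $H\subseteq K$. Its components are totally geodesic hyperk\"ahler submanifolds, and $N_K(H)/H$ acts freely on it. The strata of type $H$ are the components of the smooth quotient $M_H\slll(N_K(H)/H)$.

\begin{theorem}[{Heinzner--Loose \cite{HL}, Mayrand \cite[Theorems 1.3 and 1.4]{May}}]\label{thm:known}
Suppose that the action extends to an $\I$-holomorphic action of $G\coloneqq K_\C$.
\begin{itemize}
\item[\textup{(i)}] The set of \defn{semistable} points, those whose $G$-orbit closure meets $\mu_\R^{-1}(0)$, is open.
\item[\textup{(ii)}] Let $x\in\mu^{-1}(0)$ and $H\coloneqq G_x$. There is a complex-symplectic representation $W$ of $H$, with quadratic moment map $\Phi_W$, such that $M$ near $x$ is isomorphic as a complex-Hamiltonian manifold to $G\times_H(\h^\circ\times W)$ near $[1,0,0]$. The moment map of this model is $[g,\xi,w]\mapsto\Ad_g^*(\xi+\Phi_W(w))$.
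\item[\textup{(iii)}] The quotient $M\slll K$ is a complex space, and its strata are complex submanifolds forming a Whitney stratification. Near the image of $x$, it is isomorphic as a stratified complex space to the affine variety $\Phi_W^{-1}(0)\sll H$ with its orbit-type strata.
\end{itemize}
\end{theorem}

The strata of the affine variety in (iii) are locally closed subvarieties. Hence, for every stratum $S$, the strata of smaller dimension form a closed analytic set which contains $\overline S\setminus S$.

\section{Plurisubharmonic functions}\label{sec:psh}

In this section we prove Theorem \ref{thm:structure} and Corollary \ref{cor:main}. Distance functions supply plurisubharmonic functions, and the heat flow makes the null spaces of their quaternionic Hessians parallel. The splitting comes from the smallest such null space.

\subsection{Distance functions}

\begin{lemma}\label{lem:distance}
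Let $A\subseteq M$ be closed and non-empty, let $r\coloneqq d(\cdot,A)$, and let $x\notin A$. For every small $\e>0$, there is a function $r_\e\ge r$, smooth near $x$, such that $r_\e(x)=r(x)$, $|\nabla r_\e|=1$, and
\begin{equation}\label{eq:comparison}
\Delta_Lr_\e\le\frac{4-|\nabla_Lr_\e|^2}{r-\e}
\end{equation}
at $x$, for every quaternionic line $L$. Moreover, $\cH r\le g/r$ on $M\setminus A$ as distributions.
\end{lemma}

\begin{proof}
Let $\gamma$ be a shortest unit-speed geodesic from $A$ to $x$, and let $r_\e\coloneqq\e+d(\gamma(\e),\cdot)$. This function is smooth near $x$. Put $\ell=r(x)-\e$, and parametrize the segment from $\gamma(\e)$ to $x$ by $t\in[0,\ell]$. Extend a unit vector $Y\in T_xM$ by parallel transport. The index lemma, applied to the normal component of $tY/\ell$, gives
\[
\nabla^2r_\e(Y,Y)\le\frac{1-\ip{Y,\nabla r_\e}^2}{\ell}-\int_0^\ell\frac{t^2}{\ell^2}\Rm(Y,\dot\gamma,\dot\gamma,Y)\,dt.
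\]
Add these inequalities for the four vectors $\I_aY$. The curvature terms cancel by Lemma \ref{lem:curv}, and we get \eqref{eq:comparison}.

The function $r$ is locally semiconcave off $A$. Its distributional Hessian is therefore a measure with non-positive singular part. The absolutely continuous part is the pointwise Hessian, which exists almost everywhere and is at most $\nabla^2r_\e$. Letting $\e\to0$ proves the last claim.
\end{proof}

\subsection{The heat flow}

\begin{proposition}\label{prop:heat}
Let $u$ be a non-negative Lipschitz plurisubharmonic function, and let $u_t\coloneqq e^{t\Delta}u$. Then, for $t>0$, the function $u_t$ is smooth, non-negative and plurisubharmonic, with bounded gradient. For all small $t>0$, the kernel of $\cH u_t$ is a parallel quaternionic subbundle $\cK(u)\subseteq TM$ independent of $t$.
\end{proposition}

\begin{proof}
The gradient bound follows from (A4). Let $\phi\in C_c^\infty(\cQ)$ be non-negative and let $\phi_t\coloneqq e^{t\Delta}\phi$. The non-negative elements of $\cQ$ form a closed convex cone invariant under parallel transport. Hence, the distance from $\phi_t$ to this cone is an $L^2$ subsolution of the scalar heat equation. It vanishes initially, so $\phi_t\ge0$.

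By \eqref{eq:commute}, we have $\dv\phi_t=e^{t\Delta}\dv\phi$. By (A4), both $\phi_t$ and $\dv\phi_t$ are integrable. Take compactly supported cutoffs $0\le\chi_j\le1$ tending to $1$, with $|d\chi_j|\le1/j$. Since $du$ is bounded,
\[
\int\ip{\cH u_t,\phi}=-\int\ip{e^{t\Delta}du,\dv\phi}=-\int\ip{du,\dv\phi_t}
=\lim_{j\to\infty}-\int\ip{du,\dv(\chi_j\phi_t)}.
\]
This is non-negative by \eqref{eq:weak}, so $\cH u_t\ge0$.

By Lemma \ref{lem:commute}, $\cH u_t$ solves the heat equation for sections of $\cQ$. The last claim is now Hamilton's strong maximum principle for non-negative symmetric tensors \cite[Lemma 8.2]{Ham}, which is a local result and needs no curvature bounds.
\end{proof}

\subsection{The splitting}

\begin{proof}[Proof of Theorem \ref{thm:structure}\textup{(i)} and \textup{(ii)}]
Among all non-negative Lipschitz plurisubharmonic functions on $M$, choose $u$ such that $\cK(u)$ has minimal rank. For any other such function $v$, we have $\cK(u+v)=\cK(u)\cap\cK(v)$. Hence, $\cK(u)\subseteq\cK(v)$.

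By de Rham's theorem, the parallel subbundle $\cK(u)$ is tangent to the first factor of a splitting $\widetilde M=P\times N$ invariant under $\Gamma\coloneqq\pi_1(M)$. For small $t$, the lift of $v_t$ is non-negative and harmonic on each $P\times\{y\}$, so it is constant there by (A1). Letting $t\to0$, we conclude:
\begin{equation}\label{eq:constant}
\text{the lift of every such $v$ is constant along $P$.}
\end{equation}
In particular, for small $t$, the lift of $u_t$ is a $\Gamma$-invariant function on $N$. It is strictly plurisubharmonic by the definition of $\cK(u)$. This proves (ii).

Suppose that $\Gamma$ is not cocompact on $P$. Then, there are points $x_0,x_1,x_2,\ldots$ of $P$ with $d(x_0,\Gamma x_j)\to\infty$. The functions
\[
b_j\coloneqq d(x_0,\Gamma x_j)-d(\cdot,\Gamma x_j)
\]
on $P$ are $\Gamma$-invariant and $1$-Lipschitz, and they vanish at $x_0$. A subsequence converges locally uniformly to a function $b$, which is plurisubharmonic by Lemma \ref{lem:distance}. For large $j$, the maximum of $b_j$ on the closed unit ball about $x_0$ is $1$, so $b$ is not constant. Therefore, $\log(1+e^b)$, viewed as a function on $P\times N$, descends to a non-negative Lipschitz plurisubharmonic function on $M$. This contradicts \eqref{eq:constant}.
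\end{proof}

\subsection{Volume growth}

We now prove Theorem \ref{thm:structure}(iii), by an estimate of Chern--Levine--Nirenberg type. Let $\Omega\coloneqq\omega_\J+i\omega_\K$, which is a parallel $(2,0)$-form for $\I$. For $A\in\cQ$, viewed as an endomorphism, let $\Omega_A\coloneqq\Omega(A\cdot,\cdot)$. The following identity is a version of the description of $\cH$ by the operator $\partial\partial_{\J}$ in \cite{AV}.

\begin{lemma}\label{lem:exact}
Let $u$ be smooth and let $\beta\coloneqq\frac12\Omega(\nabla u,\cdot)$. Then, $\partial\beta=\Omega_{\cH u}$.
\end{lemma}

\begin{proof}
View $S\coloneqq\nabla^2u$ as an endomorphism. Then, $2d\beta(Y,Z)=\Omega(SY,Z)+\Omega(Y,SZ)$. The $(2,0)$-part is obtained by replacing $S$ with its $\I$-linear part $S'=\frac12(S-\I S\I)$. Since $\K S'\K=\J S'\J$, we have $\Omega(Y,S'Z)=\Omega(-\J S'\J Y,Z)$. Finally, $S'-\J S'\J=2\cH u$.
\end{proof}

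\begin{proof}[Proof of Theorem \ref{thm:structure}\textup{(iii)}]
Let $u$ be the function on $M$ given by (ii), and let $A\coloneqq\cH u$. Let $\sigma_k$ be the $k$th elementary symmetric function of the quaternionic eigenvalues $\lambda_j\ge0$ of $A$. Thus, $\sigma_0=1$ and $\sigma_m>0$ everywhere.

At any point, there are linear coordinates adapted to $A$ and to the metric in which $\Omega=\sum dz_j\wedge dw_j$ and $\Omega_A=\sum\lambda_j\,dz_j\wedge dw_j$. For $1\le k\le m$, put
\[
\Theta_k\coloneqq\Omega_A^{k-1}\wedge\Omega^{n-k}\wedge\overline\Omega^n.
\]
The coordinates show that $|\Theta_k|\le C\sigma_{k-1}$, and that $\Omega_A\wedge\Theta_k$ is a non-zero constant times $\sigma_k\,d\mathrm{vol}$. By Lemma \ref{lem:exact} and consideration of types, $\Omega_A\wedge\Theta_k=d(\beta\wedge\Theta_k)$.

Take a cutoff supported in $B_{2R}$ and equal to $1$ on $B_R$, with gradient at most $2/R$. Since $\beta$ is bounded, Stokes' theorem gives
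\[
\int_{B_R}\sigma_k\le\frac CR\int_{B_{2R}}\sigma_{k-1}.
\]
Iterating, we obtain for $R\ge1$
\[
0<\int_{B_1}\sigma_m\le\int_{B_R}\sigma_m\le CR^{-m}|B_{2^mR}|.\qedhere
\]
\end{proof}

\subsection{Compact subvarieties}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Suppose first that $M$ has holonomy $\Sp(n)$. Then, either $P$ or $N$ is a point. If $N$ is a point, $M$ is compact by Theorem \ref{thm:structure}(i). Suppose instead that $M$ is simply connected. Then, $P$ is a compact factor of $M$. Hence, $P$ is a point under either hypothesis, and (i) and (ii) follow.

For (iii), we use Wirtinger's inequality as in Verbitsky's work on compact manifolds \cite{Ver}. Let $Z$ be a compact irreducible subvariety of dimension $k>0$ for a complex structure $\mathsf L$. The function
\[
F(\mathsf L')\coloneqq\int_Z\omega_{\mathsf L'}^k
\]
on the sphere of complex structures depends only on the class $[Z]\in H_{2k}(M,\mathbb Z)$. Only forms of type $(k,k)$ for $\mathsf L$ contribute to the integral, so $F$ is invariant under rotations about the axis through $\mathsf L$.

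We claim that $F$ is not constant. Otherwise, equality holds in Wirtinger's inequality for every complex structure, so the tangent spaces of $Z$ at smooth points are quaternionic. Let $u$ be as in (i). The trace of $\nabla^2u$ on a quaternionic subspace equals that of $\cH u$, and so is positive. Hence, $dd^c_{\mathsf L}u\wedge\omega_{\mathsf L}^{k-1}$ is a positive form on the smooth locus of $Z$. This contradicts Stokes' theorem for compact analytic sets.

A non-constant function on the sphere has at most one axis of rotational symmetry. Thus, each homology class is represented by such a subvariety for at most two complex structures, and there are only countably many classes.
\end{proof}

\section{Growth of Killing fields}\label{sec:growth}

We now prove Theorem \ref{thm:growth}. The idea is that, on each quaternionic line, $|X|^{-2}$ behaves like a positive superharmonic function on $\R^4$. Such a function cannot decay faster than $r^{-2}$.

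\subsection{A differential inequality}

Let $X$ be a Killing field preserving the real span of $\I,\J,\K$. Then, $\nabla X=A+B$, where $A$ commutes with $\I,\J,\K$ and $B$ is a constant element of their span. Let $c$ be the operator norm of $B$, so that $c=0$ when $X$ is tri-holomorphic.

\begin{lemma}\label{lem:V}
On $\{X\ne0\}$, the function $V\coloneqq|X|^{-2}$ satisfies
\[
\Delta_LV\le8c\,V^{1/2}|\nabla_LV|
\]
for every quaternionic line $L$. In particular, if $X$ is tri-holomorphic and non-zero, then $V:M\to(0,\infty]$ is superharmonic.
\end{lemma}

\begin{proof}
Let $\varphi\coloneqq|X|^2$ and let $Y\in L$ be a unit vector. Since $X$ is a Jacobi field along geodesics,
\[
\nabla^2\varphi(Y,Y)=2|\nabla_YX|^2-2\Rm(Y,X,X,Y).
\]
Sum over the vectors $\I_aY$. The curvature terms cancel by Lemma \ref{lem:curv}, and the cross terms between $A$ and $B$ cancel because $\sum_a\I_a^{-1}B\I_a=0$. Thus, $\Delta_L\varphi\ge8|AY|^2$.

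Put $q\coloneqq|\nabla_L\varphi|/(2|X|)$. The components of $\nabla_L\varphi$ are $2\ip{\I_aAY+B\I_aY,X}$, so $q\le|AY|+c$. It follows that $q^2-|AY|^2\le2cq$. Therefore,
\[
\Delta_LV=-\frac{\Delta_L\varphi}{\varphi^2}+\frac{2|\nabla_L\varphi|^2}{\varphi^3}
\le\frac{8(q^2-|AY|^2)}{\varphi^2}\le\frac{16cq}{\varphi^2}=8c\,V^{1/2}|\nabla_LV|.\qedhere
\]
\end{proof}

\subsection{Proof of the growth theorem}

Assume that $X\ne0$, let $r\coloneqq d(p,\cdot)$, and let $a\coloneqq\max_{\overline B_1}|X|>0$. Fix $b>4c$ and $R>1$, and put
\[
\ell(r)\coloneqq a+b\log r,\qquad v(r)\coloneqq\int_r^R\frac{2\,dt}{t^3\ell(t)^2}\qquad(1\le r\le R).
\]
Then, $v'<0$ and $0\le v\le r^{-2}\ell^{-2}$. Moreover,
\begin{equation}\label{eq:barrier}
v''+\frac{3v'}r=\frac{4b}{r^4\ell^3}>\frac{16c}{r^4\ell^3}\ge8c\,v^{1/2}|v'|.
\end{equation}

We claim that $V\ge v(r)$ on $\{1\le r\le R\}$. This holds where $r=1$ or $r=R$. If it fails, then $V-v(r)$ has a negative minimum at an interior point $x$. With $r_\e$ as in Lemma \ref{lem:distance}, the smooth function $V-v(r_\e)$ also has a local minimum at $x$. Let $L$ be the quaternionic line containing $\nabla r_\e(x)$. At $x$, we have $V<v$ and $|\nabla_LV|=|v'|$. By Lemma \ref{lem:V} and \eqref{eq:comparison},
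\[
8c\,v^{1/2}|v'|\ge\Delta_LV\ge v''+v'\Delta_Lr_\e\ge v''+\frac{3v'}{r-\e}.
\]
Letting $\e\to0$ contradicts \eqref{eq:barrier}, and the claim follows.

Now let $R\to\infty$. We get $V\ge\frac34r^{-2}\ell(2r)^{-2}$ for $r\ge1$, which proves (ii). If $c=0$, we can also let $b\to0$, and we obtain $|X|\le ar$ for $r\ge1$. Rescaling the metric replaces the unit ball by any ball about $p$, which proves (i).\qed

\section{Global structure of hyperk\"ahler quotients}\label{sec:quotient}

This section is devoted to Theorem \ref{thm:quotient}. Throughout, $(M,K,\mu)$ is complete, connected and tri-Hamiltonian.

\subsection{Integrability}

By Theorem \ref{thm:growth}, the vector field $x^\#+\I y^\#$ has at most linear growth for all $x,y\in\mathfrak k$. Since $M$ is complete, so are these vector fields. By Palais's theorem, they integrate to a holomorphic action of the universal cover of the identity component of $K_\C$. The inclusion $K\subseteq K_\C$ is a homotopy equivalence, so this action combines with that of $K$ to give an action of $K_\C$. The same applies to every complex structure.

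This proves Theorem \ref{thm:quotient}(i), and we can now use Theorem \ref{thm:known} freely.

\subsection{Functions on a stratum}

Let $S$ be a stratum of $M\slll K$ of positive dimension. We write $\Delta_S$ for its Laplacian. Call a subset of $S$ \defn{bounded} if its closure in $M\slll K$ is compact. The manifold $S$ is usually incomplete, so we need substitutes for two standard tools: Hessian comparison and the maximum principle. The first comes from the fact that reduction preserves the quaternionic Hessian.

\begin{lemma}\label{lem:section}
Let $x\in\mu^{-1}(0)$ lie over $y\in S$. There is a smooth local section $s$ from a neighbourhood of $y$ in $S$ to $\mu^{-1}(0)$, with $s(y)=x$, such that $ds_y$ is a quaternionic-linear isometric embedding and
\[
\cH(w\circ s)=s^*\cH w\quad\text{at }y
\]
for every function $w$ which is smooth near $x$ in $M$.
\end{lemma}

\begin{proof}
By \S\ref{sec:hkq}, we may assume that $K$ acts freely. Then, $Z\coloneqq\mu^{-1}(0)\to S$ is a Riemannian submersion with quaternionic horizontal spaces. Define $s$ by lifting the geodesics through $y$ to horizontal geodesics of $Z$ through $x$. If $\widetilde Y$ is the horizontal lift of $Y\in T_yS$, then
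\[
\nabla^2(w\circ s)(Y,Y)=\nabla^2w(\widetilde Y,\widetilde Y)+dw(\mathrm{II}(\widetilde Y,\widetilde Y)),
\]
where $\mathrm{II}$ is the second fundamental form of $Z$. We have $d\mu\circ\mathrm{II}=-\nabla^2\mu$ on $TZ$, and $d\mu$ is injective on the normal space. Since $\cH\mu=0$ by Lemma \ref{lem:moment}, it follows that $\sum_a\mathrm{II}(\I_a\widetilde Y,\I_a\widetilde Y)=0$.
\end{proof}

In particular, invariant pluriharmonic functions descend to harmonic functions on $S$. Also, every smooth invariant function on $M$ descends to a function whose gradient and Laplacian are bounded on bounded subsets of $S$.

\begin{lemma}\label{lem:max}
Let $F:S\to[-\infty,\infty)$ be continuous, bounded above, and not identically $-\infty$. Suppose that $F=-\infty$ outside a bounded set. Then, for all $B,\eta>0$, there are a point $y\in S$ and a smooth function $\psi$ near $y$ such that $F+\psi$ has a local maximum at $y$, and
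\[
F(y)>\sup F-\eta,\qquad\Delta_S\psi(y)\ge B|\nabla\psi(y)|^2-\eta.
\]
\end{lemma}

\begin{proof}
Let $y_0\in\overline S$ be the limit of a maximizing sequence. If $y_0\in S$, take $y=y_0$ and $\psi=0$.

Otherwise, by \S\ref{sec:hkq}, there is a holomorphic map $f$ from a neighbourhood of $y_0$ to some $\C^k$ which vanishes on $\overline S\setminus S$ and nowhere on $S$. Choose a compact neighbourhood $U$ of $y_0$ in $\overline S$ on which $\log|f|^2<-1$. The function $\log|f|^2$ is subharmonic on the K\"ahler manifold $S$. Hence, $\psi_0\coloneqq-\log(-\log|f|^2)$ satisfies
\[
\psi_0<0,\qquad\Delta_S\psi_0\ge|\nabla\psi_0|^2
\]
on $U\cap S$, and it tends to $-\infty$ along $U\setminus S$.

Let $\theta\ge0$ be a smooth invariant function on $M$ which vanishes exactly on the orbit over $y_0$, and put $\psi\coloneqq\e\psi_0-\delta\theta$. Fix $\delta>0$. As $\e\to0$, the supremum of $F+\psi$ on $U\cap S$ tends to $\sup F$, while its supremum on $\partial U\cap S$ stays below $\sup F$ by a fixed amount. For small $\e$, the supremum is therefore attained at an interior point $y\in S$, and $F(y)\ge F(y)+\psi(y)>\sup F-\eta$. By Lemma \ref{lem:section},
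\[
\Delta_S\psi-B|\nabla\psi|^2\ge(\e-2B\e^2)|\nabla\psi_0|^2-C\delta-CB\delta^2.
\]
This is at least $-\eta$ if we choose first $\delta$ and then $\e$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quotient}\textup{(ii)}]
Average the function of Corollary \ref{cor:main}(i) over $K$. It descends to a function $F$ on $S$. If $\overline S$ is compact, then $F$ is bounded, and Lemma \ref{lem:section} gives $\Delta_SF\ge c>0$. But at the point provided by Lemma \ref{lem:max}, we have $\Delta_SF\le-\Delta_S\psi\le\eta$. This is a contradiction for $\eta<c$.
\end{proof}

\subsection{A Liouville theorem}

The two lemmas allow us to run the gradient estimate of Cheng--Yau \cite{CY} on a stratum.

\begin{proposition}\label{prop:liouville}
Let $h$ be a positive harmonic function on a stratum $S$, and suppose that $|d\log h|$ is bounded on bounded sets. Then, $h$ is constant.
\end{proposition}

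\begin{proof}
Let $k\coloneqq\dim S>0$ and $Q\coloneqq|d\log h|^2$, and suppose that $Q\not\equiv0$. Since $S$ is Ricci-flat and $\Delta_S\log h=-Q$, Bochner's formula gives
\begin{equation}\label{eq:bochner}
\Delta_S\log Q\ge\frac2kQ-2Q^{1/2}|\nabla\log Q|-|\nabla\log Q|^2\ge\frac Qk-(k+1)|\nabla\log Q|^2
\end{equation}
wherever $Q>0$.

Let $r$ be the distance in $M$ from a fixed $K$-orbit. It descends to $S$, and its sublevel sets are bounded because $M$ is complete. For large $R$, apply Lemma \ref{lem:max} with $B=2k+2$ to
\[
F\coloneqq\log Q+2\log(R^2-r^2),
\]
extended by $-\infty$ where $r\ge R$. We get a point $y$ and a function $\psi$.

By Lemmas \ref{lem:distance} and \ref{lem:section}, there is a smooth function $w\ge r^2$ near $y$ such that, at $y$,
\[
w=r^2,\qquad|\nabla w|\le2R,\qquad\Delta_Sw\le3k.
\]
(If $r(y)=0$, use the squared distance from a point over $y$.) Put $\tau\coloneqq2\log(R^2-w)$. Then, $\log Q+\tau+\psi$ has a local maximum at $y$. So, by \eqref{eq:bochner}, at this point
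\[
\frac Qk\le-\Delta_S\tau-\Delta_S\psi+(2k+2)(|\nabla\tau|^2+|\nabla\psi|^2)\le\frac{CR^2}{(R^2-r^2)^2}+\eta,
\]
where $C$ depends only on $k$. Letting $\eta\to0$, we get $\sup e^F\le kCR^2$. Letting $R\to\infty$ then gives $Q\equiv0$, a contradiction.
\end{proof}

\subsection{The image of the moment map}

Let $K=T$ be a torus acting effectively. We can then add any constant to $\mu$.

\begin{lemma}\label{lem:open}
The map $\mu_\C$ is open.
\end{lemma}

\begin{proof}
Let $x\in M$, and translate $\mu$ so that $\mu(x)=0$. In the model of Theorem \ref{thm:known}(ii), the moment map is $\xi+\Phi_W(w)$, with $\xi\in\h^\circ$. The identity component of $H$ is a torus, so $W$ has Darboux coordinates $z_j,w_j$ of weights $\pm\chi_j$, and $\Phi_W=\sum z_jw_j\chi_j$ up to sign. Since the action is effective, the $\chi_j$ span $\h^*$. Hence, the image of every neighbourhood of $x$ is a neighbourhood of $0$.
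\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quotient}\textup{(iii)}]
It suffices to show that $0$ is a value of $\mu$. We use induction on $\dim T$. Write $T=T'\times S^1$ and $\mu=(\mu',\mu'')$. By induction, $Z\coloneqq(\mu')^{-1}(0)$ is non-empty.

Suppose that $\mu''$ does not vanish on $Z$. By Lemmas \ref{lem:moment} and \ref{lem:section}, the functions $\mu''_a$ and $1/|\mu''|$ are harmonic on each stratum $S$ of $M\slll T'$. The last one is positive and smooth near the closed set $Z$, so Proposition \ref{prop:liouville} shows that it is constant on $S$. Then, $0=\Delta_S|\mu''|^2=2\sum_a|\nabla\mu''_a|^2$. Thus, $\mu''$ is constant on each stratum, and takes only countably many values on $Z$.

Now let $x\in Z$. By Theorem \ref{thm:known}(i), $x$ has a neighbourhood of points which are semistable for $T'$. By Lemma \ref{lem:open}, for every $\zeta\in\C$ near $\mu''_\C(x)$, this neighbourhood contains a point with $\mu_\C=(0,\zeta)$. The closure of its $T'_\C$-orbit meets $(\mu'_\R)^{-1}(0)$, and $\mu_\C$ is constant on this closure. So $\mu''_\C$ takes the value $\zeta$ on $Z$. This gives uncountably many values, a contradiction.
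\end{proof}

\subsection{The fibres of the moment map}

It remains to prove Theorem \ref{thm:quotient}(iv). A decomposition of a fibre splits the function $1/|\mu|$ into two potentials. We will show that each potential is locally a function of $\mu$, and then that one of them is constant.

The first step is a quaternionic version of the solution of the Poincar\'e--Lelong equation in \cite{MSY,NT}. It uses the following way of spreading out a test section.

\begin{lemma}\label{lem:spread}
Let $\phi\in C_c^\infty(\cQ)$. For all large $R$, there is $\phi_R\in C_c^\infty(\cQ)$, supported in $B_{2R}$, such that
\[
|\phi_R|+|\dv\phi_R|\le C_\phi/|B_R|
\quad\text{and}\quad
\int\ip{\rho,\phi_R}=\int\ip{\rho,\phi}
\]
for every smooth section $\rho$ of $\cQ$ with $\Delta\rho=0$.
\end{lemma}

\begin{proof}
Let $\kappa$ be an even Schwartz function with $\kappa(0)=1$, whose Fourier transform is supported in $[-1,1]$. Put $\phi_R\coloneqq\kappa(R\sqrt{-\Delta})\phi$. The claim on supports follows from (A5). The function $t\mapsto\int\ip{\rho,\cos(t\sqrt{-\Delta})\phi}$ is even and has zero second derivative, so it is constant. This gives the equality of integrals.

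For the bound, write $\kappa(R\sqrt{-\Delta})=DAD$, where $D\coloneqq(1-R^2\Delta)^{-n-1}$ and $A$ is bounded on $L^2$ uniformly in $R$. Express $D$ as an integral of heat operators. By (A4) and the Bishop--Gromov inequality, the integral kernel of $D$ satisfies $\|D(x,\cdot)\|_{L^2}\le C|B_R(x)|^{-1/2}$. Hence, the kernel of $\kappa(R\sqrt{-\Delta})$ is at most $C/|B_R|$ on $B_{2R}\times B_{2R}$. This argument applies both to $\cQ$ and to $1$-forms, so \eqref{eq:commute} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quotient}\textup{(iv)}]
We may assume that the generator $X$ of the circle action is non-zero, and that the fibre is $Z\coloneqq\mu^{-1}(0)$. Suppose that $Z=Z_1\sqcup Z_2$, where both sets are closed and non-empty. They are invariant, since the circle is connected. Take the base point $p$ outside $Z$, and let $M^\circ\coloneqq\{X\ne0\}$. The fixed set $M\setminus M^\circ$ is a union of submanifolds of codimension at least four, and $|X|$ is locally comparable to the distance from it.

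\emph{Step 1: the potentials.}
The function $h\coloneqq1/|\mu|$ is the increasing limit of the functions $(|\mu|^2+\e)^{-1/2}$, whose quaternionic Hessians are non-positive by Lemma \ref{lem:moment}. So $h$ is superharmonic, and $\tau\coloneqq-\cH h$ is a non-negative $\cQ$-valued measure supported on $Z$. Let $\tau_j$ be its restriction to $Z_j$, and let $\nu_j$ be the trace of $\tau_j$. By the Riesz decomposition theorem and (A1),
\[
h=h_1+h_2+c,
\]
where $h_j$ is the Green potential of $\nu_j$ and $c$ is a constant. The function $h_j$ is invariant, harmonic off $Z_j$, and unbounded near $Z_j$. In particular, it is positive.

Consider the distribution
\[
\rho\coloneqq\cH h_1+\tau_1=-\cH h_2-\tau_2.
\]
It equals $\cH h_1$ off $Z_1$ and $-\cH h_2$ off $Z_2$. Hence, it is smooth, and $\Delta\rho=0$ by Lemma \ref{lem:commute}. For $\phi\in C_c^\infty(\cQ)$, Lemma \ref{lem:spread} and (A2) give
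\[
\left|\int\ip{\rho,\phi}\right|=\left|\int\ip{\rho,\phi_R}\right|
\le\frac{C_\phi}{|B_R|}\left(\int_{B_{2R}}|dh_1|+\nu_1(B_{2R})\right)\le\frac{C'_\phi\,h_1(p)}R
\]
for all large $R$. So $\rho=0$, and $h_j$ is pluriharmonic off $Z_j$.

\emph{Step 2: the potentials are locally functions of $\mu$.}
Let $\zeta\ne0$. By Step 1, Lemma \ref{lem:section} and Proposition \ref{prop:liouville}, the function $h_j$ is constant on each stratum of $\mu^{-1}(\zeta)/S^1$. It therefore takes countably many values on the manifold $\mu^{-1}(\zeta)\cap M^\circ$, and so is locally constant there. Thus, $dh_j$ vanishes on $\ker d\mu$ over $M^\circ\setminus Z$, and by continuity over $M^\circ\setminus Z_j$. On this set, $\mu$ is a submersion, so locally $h_j=f_j\circ\mu$. The function $f_j$ is harmonic by Lemma \ref{lem:moment}.

\emph{Step 3: the Euler operator.}
The vector field $\Xi\coloneqq|X|^{-2}\sum_a\mu_a\nabla\mu_a$ on $M^\circ$ satisfies $d\mu(\Xi)=\mu$ and $|\Xi|=|\mu|/|X|$. Put
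\[
E_j\coloneqq h_j+\Xi h_j\qquad\text{on }M^\circ\setminus Z_j.
\]
Locally, $E_j=(f_j+x\cdot\nabla f_j)\circ\mu$, so $E_j$ is harmonic. Since $h+\Xi h=0$, we have $E_1=-E_2-c$ on $M^\circ\setminus Z$. Hence, $E_1$ extends to a harmonic function $E$ on $M^\circ$. Near a fixed point, one of the two expressions shows that $E=O(1/|X|)$. The fixed set has codimension at least four, so this singularity is removable, and $E$ is harmonic on $M$.

We claim that $E$ is bounded. Let $R\ge1$ and $m_R\coloneqq\max_{\overline B_R}|X|$. On $B_R$, we have $|\mu|\le|\mu(p)|+Rm_R\le CRm_R$, so
\[
|E|\le h_1+CR|dh_1|\,\frac{m_R}{|X|}
\]
almost everywhere. The function $|X|^{-2}$ is superharmonic by Lemma \ref{lem:V}, and its infimum on $B_R$ is $m_R^{-2}$. By (A2), the averages over $B_R$ of $h_1$, of $R|dh_1|$ and of $m_R^2/|X|^2$ are all bounded independently of $R$. By the Cauchy--Schwarz inequality, so is the average of $|E|^{1/2}$. The claim follows from (A3). By (A1), $E$ is a constant $E_0$.

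\emph{Step 4: the contradiction.}
Let $y\in Z_2$, and choose a small ball $U$ about $y$ whose closure misses $Z_1$. We can assume that $|\mu|\le C|X|^2$ on $U$. This is clear if $X(y)\ne0$. If $X(y)=0$, it holds because $\mu$ and $d\mu$ both vanish on the fixed component through $y$. Hence, $|\Xi|\le C|\mu|^{1/2}$ on $U\cap M^\circ$.

Consider a flow line $x(t)$ of $-\Xi$, with $x(0)\notin Z$ close to $y$. Along it, $\mu(x(t))=e^{-t}\mu(x(0))$. So its length is at most $C|\mu(x(0))|^{1/2}$, and it stays in $U\cap M^\circ$ for all $t\ge0$. The equation $E=E_0$ gives
\[
h_1(x(t))-E_0=e^t\bigl(h_1(x(0))-E_0\bigr).
\]
But $h_1$ is bounded on $U$, so $h_1(x(0))=E_0$. Thus, $h_1$ is constant near $y$.

The closed set $Z_1$ is polar, because $h$ is infinite on it, so $M\setminus Z_1$ is connected. By unique continuation, $h_1$ is constant on $M\setminus Z_1$. This contradicts its unboundedness near $Z_1$.
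\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} S.~Alesker and M.~Verbitsky, \emph{Plurisubharmonic functions on hypercomplex manifolds and HKT-geometry}, J. Geom. Anal. \textbf{16} (2006).

\bibitem{Ati} M.~F.~Atiyah, \emph{Convexity and commuting Hamiltonians}, Bull. London Math. Soc. \textbf{14} (1982).

\bibitem{Bie} R.~Bielawski, \emph{Complete hyper-K\"ahler $4n$-manifolds with a local tri-Hamiltonian $\R^n$-action}, Math. Ann. \textbf{314} (1999).

\bibitem{CG} J.~Cheeger and D.~Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. \textbf{6} (1971).

\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem{CZ} B.-L.~Chen and X.-P.~Zhu, \emph{Volume growth and curvature decay of positively curved K\"ahler manifolds}, Q. J. Pure Appl. Math. \textbf{1} (2005).

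\bibitem{CY} S.-Y.~Cheng and S.-T.~Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975).

\bibitem{DS97} A.~Dancer and A.~Swann, \emph{The geometry of singular quaternionic K\"ahler quotients}, Internat. J. Math. \textbf{8} (1997).

\bibitem{GS} V.~Guillemin and S.~Sternberg, \emph{Convexity properties of the moment mapping}, Invent. Math. \textbf{67} (1982).

\bibitem{Ham} R.~S.~Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986).

\bibitem{HHN} M.~Haskins, H.-J.~Hein and J.~Nordstr\"om, \emph{Asymptotically cylindrical Calabi--Yau manifolds}, J. Differential Geom. \textbf{101} (2015).

\bibitem{Hein} H.-J.~Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem{HL} P.~Heinzner and F.~Loose, \emph{Reduction of complex Hamiltonian $G$-spaces}, Geom. Funct. Anal. \textbf{4} (1994).

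\bibitem{Hit} N.~Hitchin, \emph{$L^2$-cohomology of hyperk\"ahler quotients}, Comm. Math. Phys. \textbf{211} (2000).

\bibitem{HKLR} N.~Hitchin, A.~Karlhede, U.~Lindstr\"om and M.~Ro\v cek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. \textbf{108} (1987).

\bibitem{KLZ} S.~Kong, P.~Li and D.~Zhou, \emph{Spectrum of the Laplacian on quaternionic K\"ahler manifolds}, J. Differential Geom. \textbf{78} (2008).

\bibitem{LS} P.~Li and R.~Schoen, \emph{$L^p$ and mean value properties of subharmonic functions on Riemannian manifolds}, Acta Math. \textbf{153} (1984).

\bibitem{LY} P.~Li and S.-T.~Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986).

\bibitem{Lic} A.~Lichnerowicz, \emph{Propagateurs et commutateurs en relativit\'e g\'en\'erale}, Publ. Math. IH\'ES \textbf{10} (1961).

\bibitem{Liu} G.~Liu, \emph{Three-circle theorem and dimension estimate for holomorphic functions on K\"ahler manifolds}, Duke Math. J. \textbf{165} (2016).

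\bibitem{May} M.~Mayrand, \emph{Stratification of singular hyperk\"ahler quotients}, Complex Manifolds \textbf{9} (2022), 261--284; arXiv:1807.05992.

\bibitem{MSY} N.~Mok, Y.-T.~Siu and S.-T.~Yau, \emph{The Poincar\'e--Lelong equation on complete K\"ahler manifolds}, Compositio Math. \textbf{44} (1981).

\bibitem{NO} Y.~Namikawa and Y.~Odaka, \emph{Canonical torus action on symplectic singularities}, arXiv:2503.15791.

\bibitem{NT} L.~Ni and L.-F.~Tam, \emph{Plurisubharmonic functions and the structure of complete K\"ahler manifolds with nonnegative curvature}, J. Differential Geom. \textbf{64} (2003).

\bibitem{Oda} Y.~Odaka, \emph{Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.

\bibitem{SC} L.~Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. \textbf{36} (1992).

\bibitem{Ver} M.~Verbitsky, \emph{Tri-analytic subvarieties of hyperkaehler manifolds}, Geom. Funct. Anal. \textbf{5} (1995).

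\bibitem{Wu} H.~Wu, \emph{An elementary method in the study of nonnegative curvature}, Acta Math. \textbf{142} (1979).

\bibitem{Yau75} S.-T.~Yau, \emph{Harmonic functions on complete Riemannian manifolds}, Comm. Pure Appl. Math. \textbf{28} (1975).

\bibitem{Yau76} S.-T.~Yau, \emph{Some function-theoretic properties of complete Riemannian manifold and their applications to geometry}, Indiana Univ. Math. J. \textbf{25} (1976).

\end{thebibliography}

\end{document}
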